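\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\Select}{\textsc{Select}}

\begin{document}

\title{On Graph Reconstruction with Fewer than $n^{3/2}$ Distance Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We break the $n^{3/2}$ barrier for reconstructing a hidden graph from distance queries.
For every connected unweighted graph with $n$ vertices and bounded degree, our randomized
algorithm finds all edges with $n^{4/3+o(1)}$ queries. If the diameter is $D$, then
$D\cdot n^{1+o(1)}$ queries suffice. The best previous bound known to us for general
bounded-degree graphs, which dates from 2013, is $\tilde O(n^{3/2})$.
\end{abstract}

\section{Introduction}
Graph reconstruction asks for the edges of a hidden graph $G=(V,E)$ when only the vertex
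set is known and an oracle reports the distance between any two chosen vertices. The problem
models the discovery of a network topology from hop counts~\cite{Beerliova}. Querying all
pairs always works. Without a degree bound, $\Omega(n^2)$ queries are needed even for
trees~\cite{RS}.

The central case is therefore that of bounded degree. Mathieu and Zhou~\cite{MZ13} gave an
algorithm with $\tilde O(n^{3/2})$ queries, and Kannan, Mathieu and Zhou~\cite{KMZ} asked
whether a near-linear number suffices. Later work has reached near-linear bounds for special
classes of graphs. We know of no improvement of the exponent $3/2$ in general.

\subsection{Query model.}
The graph is connected, undirected and unweighted. It has $n$ vertices and maximum degree at
most $\Delta$, where $\Delta\ge2$. A query $(u,v)$ returns the distance $d(u,v)$. Queries may
be chosen adaptively, and the cost of an algorithm is their number. Answers are remembered, so
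a repeated query is free. Our algorithms run in polynomial time and always output the correct
graph. Only their cost is random.

We write $d(u,A)=\min_{a\in A}d(u,a)$. The ball $N_r(v)$ consists of the vertices at distance
at most $r$ from $v$, and $N_r(A)=\bigcup_{a\in A}N_r(a)$. Note that $|N_3(v)|\le2\Delta^3$.
Logarithms are binary unless written $\ln$, and $\tilde O$ hides factors polylogarithmic in $n$.
We assume that $n$ exceeds a suitable constant.

\subsection{Results.}
For every integer $L$ with $1\le L\le\log n$, we reconstruct $G$ with
\[
(\Delta\log n)^{O(L)}\cdot n^{1+1/(3-2^{1-L})}
\]
queries (Theorem~\ref{thm:main}). For bounded degree, $L=1$ gives the known exponent $3/2$,
$L=2$ gives $\tilde O(n^{7/5})$, and $L=\lceil\log\log n\rceil$ gives $n^{4/3+o(1)}$.
A variant uses $D\cdot n^{1+o(1)}$ queries on graphs of diameter $D$
(Theorem~\ref{thm:growth}). Up to the factor $n^{o(1)}$, this answers the question
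of~\cite{KMZ} for all graphs of diameter $n^{o(1)}$, and in particular for every
bounded-degree expander. We do not obtain a near-linear bound for arbitrary diameter.

The main idea comes from Meyer's dynamic breadth-first search (BFS) in external
memory~\cite{Meyer}. There, old BFS levels predict the new ones up to an error called the
\emph{advance}. A vertex whose level drops by more than the advance forces a drop in a whole
cluster of small diameter around it. Expensive events are then charged to the sum of all
levels, which can only decrease.

We apply this reasoning to a BFS whose \emph{sources} are inserted one at a time. One
representative from each neighborhood of radius $j$ is enough to predict most levels with
advance $j$. Every expensive step lowers many levels, so there are few such steps. One further
ingredient is needed: most inserted sources must be deleted again, without invalidating the
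charges made so far.

\subsection{Organization of the paper.}
Section~\ref{sec:review} recalls earlier reconstruction algorithms and the obstacle to improving
them. Section~\ref{sec:pre} treats the selection of centers, in its known form and in the form
we need. The algorithm is given in Section~\ref{sec:alg} and analyzed in
Section~\ref{sec:analysis}. Section~\ref{sec:ext} deals with graphs of small diameter, and
Section~\ref{sec:concl} lists open problems.

\section{Review of Reconstruction Algorithms}
\label{sec:review}
\noindent{\bf Special classes.}
For bounded degree, $\tilde O(n)$ queries suffice for outerplanar and chordal graphs~\cite{KMZ},
for graphs without long induced cycles~\cite{Rong,BG23}, for graphs of bounded
treelength~\cite{BG24}, and for random regular graphs~\cite{MZ23}. For bounded-degree trees,
$\Omega(n\log n)$ queries are necessary~\cite{BG23}.

\medskip\noindent{\bf General graphs.}
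The algorithm of~\cite{MZ13,KMZ} uses the center selection of Thorup and Zwick~\cite{TZ}.
For a parameter $\theta$, it finds $\tilde O(n/\theta)$ centers such that no vertex is closer
than the nearest center to more than $\theta$ vertices. Slightly enlarged Voronoi cells of
these centers then have size $O(\theta)$ and together contain all edges. Finding the centers
and cells takes $\tilde O(n^2/\theta)$ queries, and examining the cells takes
$\tilde O(n\theta)$. The two terms balance at $\theta=\sqrt n$.

\medskip\noindent{\bf Recursion.}
Kannan, Mathieu and Zhou~\cite{KMZ} also split the cells recursively. This yields
$n^{1+o(1)}$ queries for verifying a given graph, and for reconstruction with a stronger oracle
that returns shortest paths. Our recursion follows theirs. The difficulty is that their centers
are selected with the help of a known graph. Good centers for a cell may lie far outside it.
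Testing all $n$ vertices as centers for every cell costs about $n^2/\theta$ queries in total,
which again leads to $n^{3/2}$. We show how to find the centers while testing far fewer vertices.

\section{Preprocessing}
\label{sec:pre}
A \emph{cell} is a pair $(K,S)$ with $\emptyset\ne K$ and $N_1(K)\subseteq S\subseteq V$.
We call $K$ its \emph{core} and $S$ its \emph{hull}. A \emph{decomposition of width $k$} is a
family of cells whose cores partition $V$ and whose hulls have size at most $k$. Given one,
we can find the neighbors of any vertex with at most $k$ queries, by querying the vertex against
the hull of its cell. In particular, $nk$ queries reveal $G$.

Fix a cell $(K,S)$ and put $\sigma=|S|$. For a nonempty set $A\subseteq V$ of \emph{centers},
the \emph{level} of $u\in S$ is $d(u,A)$. The \emph{gain set} of $w\in V$ is
\[
C_A(w)=\{u\in S: d(u,w)<d(u,A)\}.
\]
It consists of the vertices whose level drops if $w$ becomes a center. Gain sets can only shrink
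when $A$ grows.

\subsection{Traditional selection of centers.}
The two lemmas of this subsection adapt arguments from~\cite{TZ,MZ13,KMZ}. We prove them in the
form needed later. The first says that a cell can be split once all vertices near the centers
have small gain sets.

\begin{lemma}\label{lem:split}
Let $\theta\ge1$, and suppose that $|C_A(w)|\le\theta$ for all $w\in N_3(A)$. Assign each vertex
of $K$ to a nearest center, breaking ties arbitrarily. Let $K_a$ be the set assigned to $a$, and let
\[
S_a=\{v\in S: d(v,a)\le d(v,A)+2\}.
\]
Whenever $K_a\neq\emptyset$, the pair $(K_a,S_a)$ is a cell and $|S_a|\le4\Delta^3\theta$.
\end{lemma}
\begin{proof}
Let $u\in K_a$ and $v\in N_1(u)$. Then $v\in S$ and
\[
d(v,a)\le d(u,a)+1=d(u,A)+1\le d(v,A)+2,
\]
so $v\in S_a$.

Now let $v\in S_a\setminus N_3(a)$. Take the vertex $w$ at distance $3$ from $a$ on a shortest path
from $a$ to $v$. Then $d(v,w)=d(v,a)-3<d(v,A)$, so $v\in C_A(w)$. Thus $S_a$ is covered by $N_3(a)$
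and the gain sets of its members. This gives $|S_a|\le2\Delta^3(1+\theta)\le4\Delta^3\theta$.
\end{proof}

The second lemma makes all gain sets small within a prescribed set of candidates. We use the
following Chernoff bounds~\cite{HR} for a sum $Y$ of independent $0/1$ variables.
If $\mathbf E[Y]\ge\mu$, then $\mathbf P[Y\le\mu/2]\le e^{-\mu/8}$.
If $\mathbf E[Y]\le\mu$, then $\mathbf P[Y\ge2\mu]\le e^{-\mu/3}$.

\begin{lemma}\label{lem:select}
There is a procedure $\Select(W,\eta)$, for $\emptyset\ne W\subseteq V$ and $0<\eta\le\sigma$,
that returns a nonempty set $B\subseteq W$ of size $O((\sigma/\eta)\log n)$. It makes
\[
O\bigl((\sigma/\eta)\,(\sigma+|W|\log n)\log n\bigr)
\]
queries, all between $W$ and $S$. With probability at least $1-n^{-4}$, every $w\in W$
satisfies $|C_B(w)|\le\eta$.
\end{lemma}
\begin{proof}
Start with $X=W$ and $B=\emptyset$. Perform $\rho=\lceil3\log n\rceil$ rounds of the following
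two operations, stopping early if $X$ becomes empty.
\begin{enumerate}
\item Draw $s=\lceil16\sigma/\eta\rceil$ vertices independently and uniformly from $X$. Add them
to $B$ and query them against all of $S$.
\item Draw $q=\lceil96(\sigma/\eta)\ln n\rceil$ test vertices independently and uniformly from $S$,
and query them against all of $X$. Keep $w$ in $X$ only if at least $q\eta/(2\sigma)$ of the draws
lie in $C_B(w)$.
\end{enumerate}
The bounds on $|B|$ and on the number of queries are immediate.

Consider one round. Fix $u\in S$ and order $X$ by distance from $u$. If $u$ lies in the gain set of
the $i$-th vertex after the first operation, then none of the first $i$ vertices was drawn. So the
expected number of $w\in X$ with $u\in C_B(w)$ is at most
\[
\sum_{i=1}^{|X|}(1-i/|X|)^s\le|X|/(s+1).
\]
Summing over $u$ gives $\mathbf E\bigl[\sum_{w\in X}|C_B(w)|\bigr]\le\eta|X|/16$. Hence the expected
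number of $w\in X$ with $|C_B(w)|>\eta/4$ is at most $|X|/4$.

Since $q\eta/\sigma\ge96\ln n$, the test keeps a vertex with $|C_B(w)|\le\eta/4$ with probability
at most $n^{-8}$. It removes a vertex with $|C_B(w)|>\eta$ with probability at most $n^{-12}$.
Therefore each round multiplies $\mathbf E[|X|]$ by at most $1/4$ and adds at most $n^{-7}$.
After the last round, $\mathbf E[|X|]\le n^{-5}+2n^{-7}$.

It follows that, except with probability $n^{-5}+2n^{-7}+\rho n^{-11}\le n^{-4}$, every vertex of
$W$ has been removed, and its gain set had size at most $\eta$ at that time. Later additions to
$B$ preserve this bound.
\end{proof}

\subsection{Modified preprocessing with an advance.}
Calling $\Select(V,\theta)$ would provide centers for Lemma~\ref{lem:split}, but it is too
expensive. We call the procedure on a small sample instead.

Let $j$ be an integer with $1\le j\le n$, the \emph{advance}. Let $1\le b\le n$, and suppose that
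every ball of radius $j$ has at least $b$ vertices. Since $G$ is connected, $b=j$ is always valid.
Let $H$ consist of $\lceil(3n/b)\ln n\rceil$ independent uniform draws from $V$, and put
\[
A_0=\Select(H,\theta/4),\qquad\text{where } 1\le\theta\le\sigma .
\]
Vertices outside $H$ may still have large gain sets. However, none of them can lower many levels
by more than $j$.

\begin{lemma}\label{lem:advance}
With probability at least $1-n^{-2}-n^{-4}$, the following holds for every $w\in V$: all but at
most $\theta/4$ vertices $u\in S$ satisfy $d(u,w)\ge d(u,A_0)-j$.
\end{lemma}
\begin{proof}
A fixed ball of radius $j$ misses $H$ with probability at most $n^{-3}$. Assume that $H$ meets all
$n$ such balls and that the guarantee of Lemma~\ref{lem:select} holds. Given $w$, choose $h\in H$
with $d(w,h)\le j$. If $d(u,w)<d(u,A_0)-j$, then $d(u,h)<d(u,A_0)$, so $u\in C_{A_0}(h)$.
This set has at most $\theta/4$ members.
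\end{proof}

\section{The Refinement Algorithm}
\label{sec:alg}
The algorithm runs in $L$ phases with thresholds $n=\theta_0\ge\theta_1\ge\dots\ge\theta_L\ge1$.
Put $k_i=4\Delta^3\theta_i$. The decomposition $\mathcal D_0$ consists of the single cell $(V,V)$.
Phase $i$, for $0\le i<L$, turns a decomposition $\mathcal D_i$ of width $k_i$ into a decomposition
$\mathcal D_{i+1}$ of width $k_{i+1}$. It uses parameters $j_i$ and $b_i$ as in the previous
subsection. At the end, every vertex is queried against the hull of its cell in $\mathcal D_L$.

We describe phase $i$ for one cell $(K,S)$ and abbreviate $\theta=\theta_{i+1}$, $k=k_i$,
$j=j_i$ and $b=b_i$. If $\sigma=|S|\le\theta$, the cell is kept unchanged. Otherwise we make
\emph{attempts} to split it, each with fresh randomness, until one succeeds. An attempt first
computes $A_0$ as above and sets $A=A_0$. It then performs steps $\tau=1,2,\dots$.

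\medskip\noindent{\bf Looking around the centers.}
A step begins by \emph{exploring} every center $a\in A$ that has not been explored before.
To explore $a$, we find $N_3(a)$ by looking up the neighbors of all vertices in $N_2(a)$.
These lookups use $\mathcal D_i$, so they also work outside the current cell. We then query every
vertex of $N_3(a)$ against all of $S$.

Now $C_A(w)$ is known exactly for every $w\in N_3(A)$. If all these sets have size at most $\theta$,
the attempt \emph{succeeds}, and we replace the cell by the cells of Lemma~\ref{lem:split}.
This needs no further queries. Otherwise we choose a vertex $w_\tau\in N_3(A)$ with
$|C_A(w_\tau)|>\theta$.

\medskip\noindent{\bf Limiting the number of steps.}
Put $T=2\sigma j/\theta$, so that $T\le2n^2$. If a vertex $w_\tau$ is chosen with $\tau>T$, the
attempt \emph{fails}. Section~\ref{analysis-steps} shows that this is unlikely.

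\medskip\noindent{\bf Keeping the number of centers small.}
The natural move is to add $w_\tau$ to $A$. But this could produce about $\sigma j/\theta$ new cells,
each with a hull of size about $\theta$. The extra factor $j$ would make the next phase too expensive.
We therefore thin out the centers, on the schedule of the logarithmic method of Bentley and
Saxe~\cite{BS}.

After step $\tau$, the indices $1,\dots,\tau$ are partitioned into intervals whose lengths are the
powers of two in the binary expansion of $\tau$, longest first. Each interval has a \emph{batch}
of centers. The set $A$ is the union of $A_0$ and the current batches.

To maintain this, let $2^h$ be the largest power of two dividing $\tau$, and let
$\lambda=\lceil2\log n\rceil+2$. Step $\tau$ ends by discarding the batches of all intervals inside
$I=\{\tau-2^h+1,\dots,\tau\}$ and giving $I$ the batch
\[
\Select\bigl(\{w_t:t\in I\},\ \theta/(4\lambda)\bigr).
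\]
The candidates are all vertices chosen during $I$, including those that earlier calls did not keep.
Since $\tau\le2n^2$, there are at most $\lambda$ batches at any time. Also, each index takes part in
at most $\lambda$ of these calls, because it takes part in at most one for each value of $h$.

\begin{lemma}\label{lem:attempt}
Regardless of the random choices, an attempt makes
\[
O\bigl((\sigma/\theta)\,((n/b)\log n+\Delta^3kj)\log^2n\bigr)
\]
queries. If it succeeds, it replaces the cell by $O((\sigma/\theta)\log^3n)$ cells whose cores
partition $K$ and whose hulls have size at most $4\Delta^3\theta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:select}, computing $A_0$ takes
$O((\sigma/\theta)(\sigma+(n/b)\log^2n)\log n)$ queries. For the stated bound we use the following
sharper count of the test queries. Each round of $\Select$ draws $O((\sigma/\theta)\log n)$ test
vertices, and we only need the bound $|X|\le|H|=O((n/b)\log n)$ in each of $O(\log n)$ rounds. This gives
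$O((\sigma/\theta)(n/b)\log^3n)$ test queries, which is the first term of the claim. The remaining
$O((\sigma/\theta)\sigma\log n)$ queries are covered by the second term, since $\sigma\le k$.

Every center lies in $A_0$ or is some $w_\tau$ with $\tau\le T$. So at most
$|A_0|+T=O((\sigma/\theta)(\log n+j))$ vertices are explored, each with $O(\Delta^3k)$ queries.
The calls that create batches are free, because every $w_t$ has already been queried against all of $S$.

Each batch has size $O((\sigma\lambda/\theta)\log n)$, and there are at most $\lambda$ batches.
Hence $|A|=O((\sigma/\theta)\log^3n)$ at all times. Success is declared only after the hypothesis of
Lemma~\ref{lem:split} has been checked exactly, so that lemma gives the remaining claims.
\end{proof}

In particular, every $\mathcal D_i$ is a decomposition of width $k_i$, and the final output is always $G$.

\section{Analysis}
\label{sec:analysis}\label{analysis-steps}
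The analysis has two parts. We first bound the number of steps in an attempt, and then add up the
costs of the phases.

If no center were ever discarded, the first part would be short. Each step would lower at least
$3\theta/4$ levels within their predicted ranges, and each of the $\sigma$ ranges contains only $j$
values. Thinning can raise levels again. We show that it undoes only a small part of the progress
of each step.

\begin{lemma}\label{lem:steps}
An attempt succeeds with probability at least $1/2$.
\end{lemma}
\begin{proof}
Assume that the conclusion of Lemma~\ref{lem:advance} holds and that every call creating a batch meets
the guarantee of Lemma~\ref{lem:select}. There are at most $2n^2$ such calls, each with fresh
randomness. So the assumption is violated with probability at most $3n^{-2}+n^{-4}\le1/2$.
We show that under this assumption the attempt does not fail.

A \emph{token} is a pair $(u,\ell)$, where $u\in S$ and $\ell$ is an integer with
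\[
d(u,A_0)-j\le\ell<d(u,A_0).
\]
There are exactly $\sigma j$ tokens.

When $w_\tau$ is chosen, step $\tau$ receives the pair $(u,d(u,w_\tau))$ for every
$u\in C_A(w_\tau)$ with $d(u,w_\tau)\ge d(u,A_0)-j$. These pairs are tokens, because
$d(u,w_\tau)<d(u,A)\le d(u,A_0)$. By Lemma~\ref{lem:advance}, there are more than $3\theta/4$ of them.

Whenever a batch $B$ is created for an interval containing $t$, step $t$ gives up those of its tokens
$(u,\ell)$ for which $\ell<d(u,B)$. For such a token, $\ell=d(u,w_t)$ and hence $u\in C_B(w_t)$.
So step $t$ gives up at most $\theta/(4\lambda)$ tokens on each occasion. There are at most $\lambda$
occasions. Consequently, every step holds more than $\theta/2$ tokens at all times after its vertex
has been chosen.

Next we claim that no token is ever held by two steps at once. Consider the moment at which $w_\tau$
is chosen. Every earlier step $t$ lies in exactly one current interval. Let $B\subseteq A$ be the batch
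of that interval. All tokens $(u,\ell)$ that step $t$ still holds survived the creation of $B$, so
\[
\ell\ge d(u,B)\ge d(u,A).
\]
In contrast, all tokens $(u,\ell)$ given to step $\tau$ satisfy $\ell<d(u,A)$. They therefore differ
from all tokens currently held, which proves the claim.

Thus, whenever a vertex $w_\tau$ is chosen, $\tau\theta/2<\sigma j$. This means $\tau<T$, so the
attempt does not fail.
\end{proof}

We now add up the costs. Let $\Gamma=c\Delta^3\log^3n$ for a sufficiently large absolute constant $c$.

\begin{lemma}\label{lem:phase}
The decomposition $\mathcal D_i$ has at most $\Gamma^in/\theta_i$ cells. Phase $i$ makes
\[
O\Bigl(\Gamma^{i+3}\cdot\frac{n}{\theta_{i+1}}\cdot\Bigl(\frac n{b_i}+\theta_ij_i\Bigr)\Bigr)
\]
queries, both in expectation and with probability at least $1-n^{-2}$.
\end{lemma}
\begin{proof}
In phase $i$ we have $\sigma/\theta\le4\Delta^3\theta_i/\theta_{i+1}$. By Lemma~\ref{lem:attempt}, each
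cell is replaced by at most $\Gamma\theta_i/\theta_{i+1}$ cells. The first claim follows by induction.

By the same lemma, one attempt costs
\[
O\bigl(\Delta^9\log^3n\cdot(\theta_i/\theta_{i+1})\cdot(n/b_i+\theta_ij_i)\bigr)
\]
queries. By Lemma~\ref{lem:steps}, a cell needs at most two attempts in expectation. It needs more
than $\lceil3\log n\rceil$ attempts with probability at most $n^{-3}$. There are at most $n$ cells,
since the cores are nonempty and disjoint. Multiplying the cost of an attempt by $O(\log n)$ and by
$\Gamma^in/\theta_i$ gives the second claim, as $\Delta^9\log^4n\le\Gamma^3$.
\end{proof}

It remains to choose the parameters.

\begin{theorem}\label{thm:main}
Let $1\le L\le\log n$ be an integer and let $x=1/(3-2^{1-L})$. Every connected unweighted graph with
$n$ vertices and maximum degree at most $\Delta$ can be reconstructed with
\[
(\Delta\log n)^{O(L)}\cdot n^{1+x}
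\]
distance queries, in expectation and with probability at least $1-1/n$. In particular,
$n^{4/3}(\Delta\log n)^{O(\log\log n)}$ queries suffice, and $n^{4/3+o(1)}$ queries suffice whenever
$\Delta=n^{o(1)}$.
\end{theorem}
\begin{proof}
Put
\[
y_i=1-2x(1-2^{-i}),\qquad\theta_i=n^{y_i},\qquad j_i=b_i=\bigl\lceil\sqrt{n/\theta_i}\,\bigr\rceil .
\]
The sequence $y_i$ decreases from $y_0=1$ to $y_L=1-x(2-2^{1-L})=x$. Moreover,
$n/b_i+\theta_ij_i\le3\sqrt{n\theta_i}$, and
\[
\tfrac32+\tfrac12y_i-y_{i+1}=1+x .
\]
By Lemma~\ref{lem:phase}, phase $i$ therefore makes $O(\Gamma^{i+3}n^{1+x})$ queries. Reading off the
edges from $\mathcal D_L$ takes at most $nk_L=4\Delta^3n^{1+x}$ further queries. Summing over the phases
proves the first bound.

Finally, $x\le1/3+2^{-L}/3$. The choice $L=\lceil\log\log n\rceil$ gives $n^x=O(n^{1/3})$ and hence the
second bound. If $\Delta=n^{o(1)}$, let $L$ tend to infinity so slowly that
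$L\log(\Delta\log n)=o(\log n)$.
\end{proof}

\section{Small Diameter and Extensions}
\label{sec:ext}
So far we have only used that a ball of radius $j$ has at least $j$ vertices. If balls grow faster,
then a smaller sample gives the same advance. Call an integer $J\ge1$ \emph{admissible} if every ball of
radius $J$ has at least $n/J^2$ vertices. Both the diameter and $\lceil n^{1/3}\rceil$ are admissible,
and so is every integer larger than an admissible one.

\begin{theorem}\label{thm:growth}
Let $J^*$ be the least admissible integer and let $1\le L\le\log n$ be an integer. Without knowing $J^*$,
one can reconstruct $G$ with
\[
(\Delta\log n)^{O(L)}\cdot n^{1+1/L}\cdot J^*
\]
queries, with probability at least $1-1/n$. In particular, if $\Delta=n^{o(1)}$ and $G$ has diameter $D$,
then $D\cdot n^{1+o(1)}$ queries suffice.
\end{theorem}
\begin{proof}
As in~\cite{Meyer}, we find the advance by doubling. For $J=1,2,4,\dots$, run the algorithm with
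\[
\theta_i=n\,(J/n)^{i/L},\qquad j_i=J,\qquad b_i=\max\{1,n/J^2\}.
\]
Abandon a run as soon as some cell has had $\lceil3\log n\rceil$ failed attempts. Stop after the first
completed run. If $J$ exceeds $n$, query all pairs.

Lemma~\ref{lem:attempt} does not depend on the balls actually having $b_i$ vertices. So a completed run
is always correct, and the count in the proof of Lemma~\ref{lem:phase} bounds the cost of every run.
We have $n/b_i\le J^2$, $\theta_{i+1}\ge J$ and $\theta_i/\theta_{i+1}\le n^{1/L}$. Hence
\[
\frac n{\theta_{i+1}}\Bigl(\frac n{b_i}+\theta_ij_i\Bigr)\le nJ+n^{1+1/L}J .
\]
Reading off the edges costs at most $4\Delta^3nJ$ queries. Thus a run costs
$(\Delta\log n)^{O(L)}n^{1+1/L}J$ queries.

The first admissible power of two is smaller than $2J^*$, which is at most $n$. For this value
Lemma~\ref{lem:steps} applies, so the run is completed with probability at least $1-L/n^2$. The costs of
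the runs up to this one form a geometric sum.

For the last claim, use $J^*\le D$ and $L=\bigl\lceil\sqrt{\log n/\log(\Delta\log n)}\,\bigr\rceil$.
\end{proof}

The theorem also covers intermediate growth rates. Suppose that the degree is bounded and that every
ball of radius $r$ has at least $\min\{n,r^g\}$ vertices, for a constant $g\ge1$. Then
$J^*\le\lceil n^{1/(g+2)}\rceil$, so $n^{1+1/(g+2)+o(1)}$ queries suffice.

\section{Conclusions}
\label{sec:concl}
Bounded-degree graphs can be reconstructed with $n^{4/3+o(1)}$ distance queries, and with $n^{1+o(1)}$
queries if their diameter is $n^{o(1)}$. Whether a near-linear bound holds for all of them remains open.
Theorem~\ref{thm:growth} shows that a polynomial lower bound beyond $n$ would have to use graphs in which
some balls of polynomial radius are still small. In our algorithm, the exponent $4/3$ arises when cells
of size $n^{1/3}$ are each tested against $n^{2/3}$ sampled vertices. Sharing these tests among cells
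might lower it. It would also be interesting to remove the factor $(\Delta\log n)^{O(\log\log n)}$,
which comes from the overlap of the hulls, and to find a deterministic algorithm with the same exponent.

\end{document}
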